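\documentclass[12pt, leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\rm(\roman*)}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\nc}{\newcommand}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\nc{\Z}{\mathbb Z}
\nc{\R}{\mathbb R}
\nc{\cmA}{\mathsf A}
\nc{\cmM}{\mathsf M}
\nc{\B}{B(\infty)}
\nc{\hB}{\widehat B(\infty)}
\nc{\hv}{\mathsf 1}
\nc{\cb}{\mathbf b}
\nc{\bfj}{\mathbf j}
\nc{\bg}{\mathscr B}
\nc{\bR}{\mathsf R}
\nc{\cT}{\mathrm T}
\nc{\tT}{\widetilde{\mathrm T}}
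\nc{\lT}{\mathcal T}
\nc{\te}{\tilde e}
\nc{\tf}{\tilde f}
\nc{\ep}{\varepsilon}
\nc{\vp}{\varpi}
\nc{\al}{\alpha}
\nc{\ga}{\gamma}
\nc{\si}{\sigma}
\nc{\Gup}{\mathrm G^{\mathrm{up}}}
\nc{\wt}{\operatorname{wt}}
\nc{\Ht}{\operatorname{ht}}
\nc{\ang}[1]{\langle #1\rangle}

\title[Faithful braid group action on extended crystals]
{Faithful braid group action on extended crystals of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Artin groups, Braid groups, Extended crystals, Word problem}
\subjclass[2020]{17B37, 20F36, 20F10}

\begin{document}

\begin{abstract}
We prove that the braid group action on the extended crystal $\hB$ is faithful
for every symmetrizable generalized Cartan matrix. More precisely, one explicit
element of $\hB$ has a free orbit, and its image under a braid shows whether
the braid is positive. By folding, the same holds for an arbitrary Artin group
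of finite rank. We then use this action to solve the word problem of every such
group in time $O(n^5)$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The \emph{extended crystal} $\hB$ of Kashiwara and Park \cite{KP} is attached
to a symmetrizable generalized Cartan matrix $\cmA=(a_{i,j})_{i,j\in I}$. Its
elements are the sequences $\cb=(b_k)_{k\in\Z}$ in the crystal $\B$ whose
terms are almost all equal to the highest weight vector $\hv$. It labels the
simple modules of a Hernandez--Leclerc category when $\cmA$ is of simply-laced
finite type, and the global basis of the bosonic extension
$\widehat{\mathcal A}$ in general.

Starting from the Saito reflections \cite{Saito}, Park \cite{Park} constructed
bijections $\bR_i$ $(i\in I)$ of $\hB$. His main theorem says that they define
an action of the braid group $\bg_\cmA$ when $\cmA$ is of finite type. He
conjectured that the action exists in arbitrary type, and that it is faithful
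(\cite[Introduction and Remark 3.5]{Park}). Kashiwara, Kim, Oh and Park proved
the existence for all symmetrizable $\cmA$ by lifting $\bR_i$ to
$\widehat{\mathcal A}$ (\cite{KKOP24}). They later showed that the action on
$\widehat{\mathcal A}$ is faithful in finite type (\cite{KKOP25}). As they
prove that only the trivial braid preserves the subalgebra
$\widehat{\mathcal A}_{<0}$, their argument also settles the faithfulness on
$\hB$ in finite type. It rests on the Garside element, which has no counterpart
in other types.

For general Artin groups, two recent preprints of OpenAI prove the $K(\pi,1)$
conjecture \cite{O1} and the parabolic intersection conjecture \cite{O2}. They
enlarge the Coxeter diagram by \emph{frame} vertices, and let the group act on
complexes over the zigzag algebra of the enlarged diagram. In \cite{O2}, the
stabilizers of the frame projectives are determined, and it is deduced that the
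word problem of every Artin group is decidable. No complexity bound is given
there. To our knowledge, polynomial bounds have been available only for special
classes, such as spherical type \cite{Charney} and diagrams with no subdiagram
of type $A_3$ or $B_3$ \cite{BCHMR}.

\smallskip

In this paper, we show that the action of $\bg_\cmA$ on $\hB$ is faithful for
\emph{every} symmetrizable $\cmA$, and that it determines the positive monoid
$\bg_\cmA^+$. Let $\hB_{\ge0}$ be the set of sequences with $b_k=\hv$ for all
$k<0$. Take any $\cb\in\hB_{\ge0}$ such that $\ep_i^*(b_0)>0$ for all $i\in I$;
an explicit choice is given in Example \ref{Ex: base}. Theorem \ref{Thm: main}
states that, for $g\in\bg_\cmA$,
$$
g\cdot\cb\in\hB_{\ge0}\quad\Longleftrightarrow\quad g\in\bg_\cmA^+ .
$$
In particular the stabilizer of $\cb$ is trivial. It follows that the action on
$\widehat{\mathcal A}$ is faithful in every symmetrizable type (Corollary
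\ref{Cor: bosonic}).

We carry out the proof for an arbitrary \emph{folding} of $\cmA$. Every Coxeter
matrix of finite rank, crystallographic or not, is a folding of a simply-laced
generalized Cartan matrix. Thus every Artin group $G$ of finite rank acts on an
extended crystal with the same properties. The main step is Theorem
\ref{Thm: connected}: for \emph{any} $\cb\in\hB$, the set
$$
\{g\in G\mid g\cdot\cb\in\hB_{\ge0}\}
$$
is connected in the Cayley graph of $G$.

Finally, the operators $\bR_i^{\pm1}$ are piecewise linear in the coordinates
given by the Kashiwara embedding, and a word of length $n$ needs only $O(n^2)$
coordinates of $O(n)$ bits each. We conclude that, in every Artin group of
finite rank, the word problem and the membership problem for the positive
monoid can be solved in time $O(n^5)$ (Theorem \ref{Thm: word}). The crystal
plays here the role of Dynnikov's coordinates \cite{Dynnikov} for the classical
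braid groups.

The strategy for Theorem \ref{Thm: connected} is borrowed from \cite{O1,O2}. We
owe to these papers the \emph{harmonic height} of a spherical coset, the use of
a Perron--Frobenius argument for larger cosets, and the idea of lowering a path
of cosets together with its segments of equal height. None of their results is
used. Our contribution is the local analysis, which takes place in the crystal.
It needs no frame and applies to all elements of $\hB$. In particular, the
null-layer obstruction by which \cite{O1,O2} treat equal heights relies on the
frame, and is replaced here by Lemma \ref{Lem: pole} and Proposition
\ref{Prop: facets}. Reading off the divisors of a positive braid from an
extreme degree is an idea of Brav and Thomas \cite{BT}.

\smallskip

Section \ref{Sec: pre} collects what we need on crystals, extended crystals and
foldings. Section \ref{Sec: convex} studies the convex functions defined by
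Saito reflections. The connectedness theorem is proved in Section
\ref{Sec: heights}, and the main theorem in Section \ref{Sec: main}. Section
\ref{Sec: word} treats the word problem.

\section{Preliminaries}\label{Sec: pre}

\subsection{Crystals}

Let $\cmA=(a_{i,j})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix
with $I$ finite. We write $\al_i$, $h_i$ and $\mathsf s_i$ for the simple
roots, coroots and reflections, so that $\ang{h_i,\al_j}=a_{i,j}$. Let $U^-$ be
the negative half of the quantum group and $\B$ its crystal \cite{K91}. The
symbols $\wt,\ep_i,\varphi_i,\te_i,\tf_i$ have their usual meaning, and
$\te_i^{\max}b:=\te_i^{\ep_i(b)}b$. A star indicates the structure transported
by the involution $*$ of $\B$. The only element with $\ep_i^*=0$ for all $i$ is
$\hv$.

Let $B_i=\{b_i(n)\mid n\in\Z\}$ be the elementary crystal:
$\wt b_i(n)=n\al_i$, $\varphi_i(b_i(n))=-\ep_i(b_i(n))=n$,
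$\tf_ib_i(n)=b_i(n-1)$, and $\ep_j=\varphi_j=-\infty$ for $j\ne i$. By
\cite[Theorem 2.2.1]{K93}, the map
\begin{equation}\label{Eq: Psi}
\Psi_i\colon\B\to\B\otimes B_i,\qquad
b\mapsto\te_i^{*\max}b\otimes b_i(-\ep_i^*(b))
\end{equation}
is a strict embedding of crystals. With $[a]_+:=\max\{a,0\}$, the tensor
product rule reads
\begin{equation}\label{Eq: tensor}
\begin{aligned}
\varphi_i(x\otimes y)&=\max\{\varphi_i(y),\ \varphi_i(x)+\ang{h_i,\wt y}\},\\
\tf_i^c(x\otimes y)&=\tf_i^{p}x\otimes\tf_i^{c-p}y,
 \qquad p=\min\{c,[\varphi_i(x)-\ep_i(y)]_+\},\\
\te_i^c(x\otimes y)&=\te_i^{c-p'}x\otimes\te_i^{p'}y,
 \qquad p'=\min\{c,[\ep_i(y)-\varphi_i(x)]_+\}.
\end{aligned}
\end{equation}
It shows that $\ep_i^*(\tf_jb)=\ep_i^*(b)$ for $j\ne i$. It also shows that, if
$\ep_i^*(b)=0$, then
\begin{equation}\label{Eq: star zero}
\varphi_i(b)\ge0,\qquad \ep_i^*(\te_i^{\max}b)=0,\qquad
\ep_i^*(\tf_i^cb)=[c-\varphi_i(b)]_+ .
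\end{equation}

The \emph{Saito reflection}
$\cT_i(b):=\tf_i^{\varphi_i^*(b)}\te_i^{*\max}b$ is a bijection from
$\{\ep_i=0\}$ to $\{\ep_i^*=0\}$ (\cite{Saito}). As in \cite{Park}, we put
$\tT_i:=\cT_i\circ\te_i^{\max}$ and $\tT_i^*:=*\circ\tT_i\circ*$. For
$b\in\B$, the definition and \eqref{Eq: star zero} give
\begin{align}
&\ep_i^*(\tT_ib)=0,\qquad
\wt(\tT_ib)=\mathsf s_i(\wt b)-\ep_i(b)\al_i,\label{Eq: wt}\\
&\tT_ib=\tf_i^{\varphi_i(b)}b\qquad\text{if }\ep_i^*(b)=0.\label{Eq: second}
\end{align}

Let $(\ ,\ )$ be the Kashiwara form on $U^-$, and let $e_i'$ and $e_i^*$ be the
adjoints of the left and right multiplications by $f_i$. Let
$\{\Gup(b)\}_{b\in\B}\subset U^-$ be the upper global basis, and let
$\lT_i=T'_{i,-1}$ be Lusztig's automorphism of the quantum group. The following
standard facts are used only in Lemma \ref{Lem: words}. See
\cite[38.1, 38.2, 40.1]{Lu93} for (a) and (b), and
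\cite{Saito,Lu96,Kimura12,Kimura17} for (c) and (d).
\begin{enumerate}[label=\rm(\alph*)]
\item We have $\ker e_i'=U^-\cap\lT_i^{-1}U^-$, $\lT_i(\ker e_i')=\ker e_i^*$
and $U^-=\ker e_i^*\oplus U^-f_i$. For homogeneous $x,y\in\ker e_i'$, the value
$(\lT_ix,\lT_iy)$ is a non-zero multiple of $(x,y)$.
\item If $(j_1,\dots,j_l)$ is a reduced word and $\epsilon=\pm1$, then
$\lT_{j_1}^{\epsilon}\cdots\lT_{j_{l-1}}^{\epsilon}f_{j_l}\in U^-$.
\item The elements $\Gup(b)$ with $\ep_i(b)=0$ span $\ker e_i'$. For such $b$,
the element $\lT_i\Gup(b)$ is a non-zero multiple of $\Gup(\cT_ib)$.
\item The coefficient of $\Gup(\tf_i^*b)$ in $\Gup(b)f_i$ is non-zero.
\end{enumerate}

\subsection{Extended crystals}

For $m\in\Z$, let $\hB_{\ge m}$ (resp.\ $\hB_{\le m}$) be the set of
$(b_k)_k\in\hB$ with $b_k=\hv$ for all $k<m$ (resp.\ $k>m$). The operators of
\cite{Park} are given by
\begin{equation}\label{Eq: R}
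(\bR_i\cb)_k=\tf_i^{*\,\ep_i(b_{k-1})}\,\tT_i(b_k),\qquad
(\bR_i^*\cb)_k=\tf_i^{\,\ep_i^*(b_{k+1})}\,\tT_i^*(b_k).
\end{equation}
They commute with the shift of the index $k$, and are conjugate to each other
under the involution $\star\colon(b_k)_k\mapsto(b_{-k}^*)_k$.

Let $\bg_\cmA=\ang{r_i\mid i\in I}$ be the braid group of $\cmA$. The braid
relation between $r_i$ and $r_j$ has length $2,3,4,6$ when
$a_{i,j}a_{j,i}=0,1,2,3$ respectively, and there is no relation when
$a_{i,j}a_{j,i}\ge4$. The next theorem is \cite[Theorem 3.4]{Park} in finite
type.

\begin{theorem}[{\cite[Section 3]{KKOP24}}]\label{Thm: action}
For any symmetrizable $\cmA$, the maps $\bR_i$ and $\bR_i^*$ are mutually
inverse, and $r_i\mapsto\bR_i$ defines an action of $\bg_\cmA$ on $\hB$.
\end{theorem}

By \eqref{Eq: R}, the map $\bR_i$ sends $\hB_{\ge m}$ into itself, and there it
acts on the $m$-th component by $\tT_i$. Hence the maps $\tT_i$ satisfy the
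braid relations as well.

\subsection{Artin groups and foldings}

Let $\cmM=(m_{s,t})_{s,t\in S}$ be a Coxeter matrix with $S$ finite. Let
$W=\ang S$ be its Coxeter group and $G=\ang{\si_s\mid s\in S}$ its Artin group.
For $T\subset S$, we denote by $G_T$ and $G_T^+$ the subgroup and the submonoid
generated by $\{\si_s\}_{s\in T}$, and we put $G^+:=G_S^+$. Let $\si_w\in G^+$
be the lift of a reduced expression of $w\in W$. Connectedness of a subset of
$S$ refers to the Coxeter diagram.

The set $T$ is \emph{spherical} if $W_T=\ang T$ is finite. We recall from
\cite{BS,Deligne} that in this case $G_T^+$ is the Artin monoid of type $T$.
Every element of $G_T$ has the form $a^{-1}a'$ with $a,a'\in G_T^+$, and any
two elements of $G_T^+$ are left divisors of a common element. An element of
$G_T^+$ having $\si_s\ne\si_t$ as left divisors also has the left divisor
$\Delta_{s,t}:=\si_s\si_t\si_s\cdots$ ($m_{s,t}$ factors).

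\begin{definition}\label{Def: folding}
A \emph{folding} of $\cmA$ onto $\cmM$ consists of a surjection
$\vartheta\colon I\to S$ with fibers $I_s$, positive real numbers $d_i$
$(i\in I)$, and a real symmetric matrix $(c_{s,t})_{s,t\in S}$ such that
\begin{enumerate}
\item $c_{s,t}=-2\cos(\pi/m_{s,t})$ if $m_{s,t}<\infty$, and $c_{s,t}\le-2$ if
$m_{s,t}=\infty$,
\item $a_{i,j}=0$ for distinct $i,j$ in the same fiber,
\item $\sum_{i\in I_s}d_ia_{i,j}=d_jc_{s,\vartheta(j)}$ for all $s\in S$ and
$j\in I$.
\end{enumerate}
\end{definition}

\begin{example}\label{Ex: folding}\
\begin{enumerate}
\item Take $S=I$, $\vartheta=\mathrm{id}$, $d_i=(\al_i,\al_i)^{1/2}$ and
$c_{i,j}=-(a_{i,j}a_{j,i})^{1/2}$ for $i\ne j$. This is the \emph{trivial
folding}, for which $G=\bg_\cmA$.
\item Every $\cmM$ is a folding of a symmetric $\cmA$ with off-diagonal entries
in $\{0,-1\}$. The construction is a variant of those in
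\cite{Crisp,Paris,HL}. For each two-element subset $e=\{s,t\}$ of $S$, choose a
symmetric $0$-$1$ matrix $N_e$, indexed by a finite set $\Omega_e$, with a
positive eigenvector $v_e$ of eigenvalue $-c_{s,t}:=2\cos(\pi/m_{s,t})$. If
$m=m_{s,t}$ is finite, take the adjacency matrix of a path with $m-1$ vertices
and $v_e(k)=\sin(k\pi/m)$. If $m=\infty$, take the $2\times2$ matrix of ones
and $v_e=(1,1)$. Set
$$
I=S\times\prod_e\Omega_e,\qquad \vartheta(s,\omega)=s,\qquad
d_{(s,\omega)}=\prod_ev_e(\omega_e).
$$
For $e=\{s,t\}$, put $a_{(s,\omega),(t,\omega')}=-N_e(\omega_e,\omega'_e)$ when
$\omega$ and $\omega'$ agree outside the $e$-th coordinate. Let all other
off-diagonal entries be $0$. Condition (iii) is then the eigenvector equation.
\end{enumerate}
\end{example}

A folding is fixed for the rest of the paper. Let $V$ be the real vector space
with basis $\{\ga_s\}_{s\in S}$ and bilinear form $(\ga_s,\ga_t)=c_{s,t}$. Put
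$V_+:=\sum_s\R_{\ge0}\ga_s$, and let $\Ht(v)$ be the sum of the coordinates of
$v\in V$. The group $W$ acts by $s(v)=v-(\ga_s,v)\ga_s$. The root $w\ga_s$ lies
in $V_+$ if $\ell(ws)>\ell(w)$, and in $-V_+$ otherwise
(\cite[Section 4.2]{BB}). We define a linear map $p$ from the root lattice of
$\cmA$ to $V$ by $p(\al_i)=d_i\ga_{\vartheta(i)}$.

\begin{lemma}\label{Lem: unfold}
If each letter $s$ of a reduced word for $W$ is replaced by a list of the
elements of $I_s$, the result is a reduced word for the Weyl group of $\cmA$.
The assignment $\si_s\mapsto\prod_{i\in I_s}r_i$ defines a homomorphism
$\iota\colon G\to\bg_\cmA$.
\end{lemma}

\begin{proof}
Put $\bar s:=\prod_{i\in I_s}\mathsf s_i$. Definition \ref{Def: folding} gives
$p\circ\bar s=s\circ p$. A root of $\cmA$ is positive if and only if its image
under $p$ lies in $V_+$. If $(s_1,\dots,s_l)$ is reduced and $i\in I_{s_l}$,
then $\bar s_1\cdots\bar s_{l-1}\al_i$ is therefore positive. Since the other
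reflections of the fiber fix $\al_i$, the first assertion follows by induction
on $l$. Similarly, for finite $m_{s,t}$, the element
$(\bar s\bar t)^{m_{s,t}}$ keeps all simple roots positive, so it is trivial.
Thus the two sides of a braid relation of $G$ become reduced words of the same
element, and so have the same image in $\bg_\cmA$.
\end{proof}

We let $G$ act on $\hB$ through $\iota$.

The set $T$ is spherical if and only if the form is positive definite on
$V_T:=\sum_{s\in T}\R\ga_s$. In that case we define $\vp_t^T\in V_T$
$(t\in T)$ by $(\vp_t^T,\ga_s)=\delta_{s,t}$ for $s\in T$. These fundamental
weights lie in $V_+\setminus\{0\}$. Let $\pi_T$ be the projection of
$V=V_T\oplus V_T^\perp$ onto $V_T^\perp$, so that
\begin{equation}\label{Eq: pi}
v-\pi_Tv=\sum_{t\in T}(\vp_t^T,v)\ga_t=\sum_{t\in T}(\ga_t,v)\vp_t^T .
\end{equation}
In particular $\pi_T\ga_s\in\ga_s+V_+$ for $s\notin T$.

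\begin{lemma}\label{Lem: PF}
Let $T$ be spherical, $v\in V_+\cap V_T^\perp$ and
$J=\{s\in S\mid(\ga_s,v)>0\}$. Then $T\cup J$ is spherical.
\end{lemma}

\begin{proof}
It suffices to treat a connected component $K$ of $T\cup J$ that meets $J$.
Write $v=\sum_sv_s\ga_s$ and $v_K=\sum_{s\in K}v_s\ga_s$. Then
$(\ga_s,v_K)\ge(\ga_s,v)\ge0$ for $s\in K$, and the last inequality is strict
for some $s$. By the Perron--Frobenius theorem, the least eigenvalue $\lambda$
of $(c_{s,t})_{s,t\in K}$ has an eigenvector $(y_s)$ with positive entries. We
get $\lambda\sum_{s\in K}y_sv_s=\sum_{s\in K}y_s(\ga_s,v_K)>0$, so $\lambda>0$.
\end{proof}

\section{Saito reflections and convex functions}\label{Sec: convex}

This section contains the properties of $\B$ on which the connectedness theorem
rests.

\subsection{Reduced words}

For a reduced word $\bfj=(j_1,\dots,j_l)$ in $I$, set
$$
B[\bfj]:=\{b\in\B\mid\ep_{j_k}(\tT_{j_{k-1}}\cdots\tT_{j_1}b)=0
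\text{ for }1\le k\le l\}.
$$
These sets are studied in \cite{Kimura17}. We include a proof of the two
properties that we need.

\begin{lemma}\label{Lem: words}\
\begin{enumerate}
\item If $\ep_j(b)=0$ for every letter $j$ of $\bfj$, then $b\in B[\bfj]$.
\item If $(i,j_1,\dots,j_l)$ is reduced, then $\tf_i^*B[\bfj]\subset B[\bfj]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By induction on $l$, we may assume $b\in B[(j_1,\dots,j_{l-1})]$. Put
$x_0=\Gup(b)$ and $y_{l-1}=f_{j_l}$. For $1\le k<l$, define
$x_k=\lT_{j_k}x_{k-1}$ and $y_{k-1}=\lT_{j_k}^{-1}y_k$. By (a)--(c), both
$x_{k-1}$ and $y_{k-1}$ lie in the algebra $\ker e'_{j_k}$, and $x_{l-1}$ is a
non-zero multiple of $\Gup(\tT_{j_{l-1}}\cdots\tT_{j_1}b)$.

We claim that $(x_k,y_kU^-)=0$ for $0\le k<l$. The weight of $y_0$ shows that
$y_0\in\sum_kf_{j_k}U^-$, which gives the case $k=0$. Let $k\ge1$. Then
$x_k\in\ker e^*_{j_k}$ is orthogonal to $y_kU^-f_{j_k}$. For homogeneous
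$z\in\ker e'_{j_k}$, the value $(x_k,y_k\lT_{j_k}z)$ is a multiple of
$(x_{k-1},y_{k-1}z)=0$. The claim now follows from the decomposition in (a).
For $k=l-1$ it says that $e'_{j_l}x_{l-1}=0$, and (c) gives $b\in B[\bfj]$.

(ii) The elements $x\in U^-$ such that $\lT_{j_k}\cdots\lT_{j_1}x\in U^-$ for
all $k\le l$ form a subalgebra. By (a), (c) and induction on $l$, it is spanned
by $\{\Gup(b)\mid b\in B[\bfj]\}$. It contains $f_i$ by (b), so (d) gives the
assertion.
\end{proof}

\begin{prop}\label{Prop: descend}
Let $\bfj=(j_1,\dots,j_l)$ be reduced. If $\cb\in\hB_{\ge0}$ and
$\ep_j^*(b_0)=0$ for every letter $j$ of $\bfj$, then
$\bR_{j_l}^{-1}\cdots\bR_{j_1}^{-1}\cb\in\hB_{\ge0}$.
\end{prop}

\begin{proof}
We apply $\star$ and Lemma \ref{Lem: words} (i). It then suffices to show that
$\bR_{j_l}\cdots\bR_{j_1}\cb\in\hB_{\le0}$ whenever $\cb\in\hB_{\le0}$ and
$b_0\in B[\bfj]$. Since $\ep_{j_1}(b_0)=0$, we have
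$\bR_{j_1}\cb\in\hB_{\le0}$. Its $0$-th component has the form
$\tf_{j_1}^{*c}\tT_{j_1}b_0$, which lies in $B[(j_2,\dots,j_l)]$ by Lemma
\ref{Lem: words} (ii). We conclude by induction on $l$.
\end{proof}

\subsection{Convex functions}

The monoid $G^+$ acts on $\B$ through the $0$-th component of $\hB_{\ge0}$.
Explicitly, $\si_s$ acts as the product of the commuting maps $\tT_i$
$(i\in I_s)$. Since any factor can be put first or last, we have, for
$i\in I_s$,
\begin{equation}\label{Eq: fiber}
\ep_i^*(\si_sb)=0,\qquad\text{and}\qquad
\si_s(\te_ib)=\si_sb\ \text{ if }\te_ib\ne0 .
\end{equation}
For $b\in\B$, we put
$$
|b|:=-p(\wt b)\in V_+,\qquad E_s(b):=\sum_{i\in I_s}d_i\ep_i(b)\ge0 .
$$

\begin{lemma}\label{Lem: rank one}
Let $b\in\B$, $s\in S$ and $u_n:=(\ga_s,|\si_s^nb|)$ for $n\ge0$.
\begin{enumerate}
\item $|\si_sb|=s|b|+E_s(b)\ga_s$.
\item $u_m+u_n\ge0$ whenever $m\ne n$.
\item $u_2\ge0$. If $u_2=0$, then $\si_s^2b=\si_sb$.
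\end{enumerate}
\end{lemma}

\begin{proof}
For distinct $i,j\in I_s$, comparing the weights of
$\tT_i\tT_jb=\tT_j\tT_ib$ gives $\ep_j(\tT_ib)=\ep_j(b)$. So (i) follows from
\eqref{Eq: wt}. It yields $u_n+u_{n+1}=2E_s(\si_s^nb)\ge0$.

Let $n\ge1$. When we apply the factors $\tT_i$ of $\si_s$ to $\si_s^nb$ one
after another, each $\tT_i$ is applied to an element of its own image. By
\eqref{Eq: second}, the element $\si_s^{n+1}b$ is thus obtained from $\si_s^nb$
by operators $\tf_i$ with $i\in I_s$. Hence $u_{n+1}\ge u_n$, with equality
only if $\si_s^{n+1}b=\si_s^nb$. Now $u_m+u_n\ge u_m+u_{m+1}\ge0$ for $m<n$,
and $2u_2\ge u_1+u_2\ge0$. This proves (ii) and (iii).
\end{proof}

For the rest of this section, $T$ is a spherical set and $\vp_t=\vp_t^T$. Let
$C:=\sum_{t\in T}\R_{\ge0}\vp_t$ be the fundamental chamber of $V_T$. For
$b\in\B$, $w\in W_T$ and $\theta\in V_T$, define
$$
\mu_w(b):=w^{-1}|\si_wb|,\qquad
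M_b(\theta):=\max_{w\in W_T}(\theta,\mu_w(b)).
$$
The function $M_b$ is convex and positively homogeneous. It is a version of the
support function of a Mirkovi\'c--Vilonen polytope, and (i) below is familiar
from that theory (\cite{Kam,BKT}).

\begin{lemma}\label{Lem: convex}
Let $b\in\B$, $s\in T$ and $\theta\in V_T$.
\begin{enumerate}
\item If $w\theta\in C$, then
$M_b(\theta)=(\theta,\mu_w(b))=(w\theta,|\si_wb|)$.
\item If $(\theta,\ga_s)\ge0$, then $M_{\si_sb}(\theta)=M_b(s\theta)$.
\item If $(\theta,\ga_s)=0$ and $\lambda\ge0$, then
$M_{\si_sb}(\theta-\lambda\ga_s)\ge M_{\si_sb}(\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $v\in W_T$ and $t\in T$. If $\ell(tv)>\ell(v)$, Lemma
\ref{Lem: rank one} (i) gives
\begin{equation}\label{Eq: edge}
\mu_v(b)-\mu_{tv}(b)=E_t(\si_vb)\,v^{-1}\ga_t .
\end{equation}
Exchanging $v$ and $tv$, we see that
$\mu_v(b)-\mu_{tv}(b)\in\R_{\ge0}v^{-1}\ga_t$ in all cases. If $v\ne w$,
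choose $t$ with $\ell(tvw^{-1})<\ell(vw^{-1})$. Then $wv^{-1}\ga_t\in-V_+$, so
$(\theta,v^{-1}\ga_t)\le0$ and $(\theta,\mu_v(b))\le(\theta,\mu_{tv}(b))$.
Induction on $\ell(vw^{-1})$ gives (i).

(ii) We can choose $w$ with $w\theta\in C$ and $w\ga_s\in V_+$. Then
$\si_w\si_s=\si_{ws}$, and by (i) both sides equal $(w\theta,|\si_{ws}b|)$.

(iii) Choose $v$ with $v\theta\in C$. The root $v\ga_s$ is orthogonal to
$v\theta$, so it is a root of the standard parabolic subgroup fixing $v\theta$.
After multiplying $v$ by an element of that subgroup, we have $v\ga_s=\ga_t$
for some $t\in T$. Put $w=vs=tv$. Then $w\theta\in C$, $w\ga_s=-\ga_t$ and
$\si_w=\si_v\si_s=\si_t\si_v$. Hence $\si_w\si_s=\si_t^2\si_v$, and
$$
M_{\si_sb}(\theta-\lambda\ga_s)\ge(\theta-\lambda\ga_s,\mu_w(\si_sb))
=M_{\si_sb}(\theta)+\lambda(\ga_t,|\si_t^2\si_vb|).
$$
The last term is non-negative by Lemma \ref{Lem: rank one} (iii).
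\end{proof}

\begin{lemma}\label{Lem: pole}
Let $s,t\in T$ be distinct with $c_{s,t}\ne0$. If $M_{\si_sb}(-\ga_s)\le0$,
then $M_{\si_sb}(\vp_t)\le0$ or $M_{\si_sb}(-\vp_t)\le0$.
\end{lemma}

\begin{proof}
Put $b'=\si_sb$. Since
$(\ga_s,|\si_s^2b|)=(-\ga_s,\mu_s(b'))\le0$, Lemma \ref{Lem: rank one} (iii)
gives $\si_sb'=b'$. By Lemma \ref{Lem: convex} (ii), we obtain
$M_{b'}(\ga_s)=M_{b'}(-\ga_s)\le0$.

Let $K=\{k\in T\mid c_{s,k}=0\}$. Apply operators $\te_i$ with
$\vartheta(i)\in K$ to $b'$ for as long as the result is non-zero, and let
$b''$ be the final element. For $k\in K$ and $\theta\perp\ga_k$, Lemma
\ref{Lem: convex} (ii) says that $M_x(\theta)=M_{\si_kx}(\theta)$ for all
$x\in\B$. By \eqref{Eq: fiber}, the functions $M_{b'}$ and $M_{b''}$ therefore
agree on $V_T\cap V_K^\perp$. This subspace contains $\ga_s$ and $\vp_t$.

In particular $M_{b''}(\pm\ga_s)\le0$, which means that
$(\ga_s,\mu_w(b''))=0$ for all $w\in W_T$. Taking $v=1$ in \eqref{Eq: edge}, we
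get $E_k(b'')c_{s,k}=0$ for all $k\in T$. Together with the choice of $b''$,
this shows that $\ep_i(b'')=0$ whenever $\vartheta(i)\in T$. Lemma
\ref{Lem: words} (i), Lemma \ref{Lem: unfold} and \eqref{Eq: wt} now give
$|\si_wb''|=w|b''|$ for all $w\in W_T$. So $M_{b''}$ is linear, and
$M_{b'}(\vp_t)+M_{b'}(-\vp_t)=0$.
\end{proof}

\section{Harmonic heights}\label{Sec: heights}

Throughout this section, $\cb$ is an arbitrary element of $\hB$. We put
$$
P_m:=\{g\in G\mid g\cdot\cb\in\hB_{\ge m}\},\qquad P:=P_0,
$$
and denote by $b(g)$ the $0$-th component of $g\cdot\cb$. Then $G^+P_m=P_m$,
and $b(ag)=a\,b(g)$ for $a\in G^+$ and $g\in P$. We call a subset of $G$
\emph{connected} if any two of its elements are joined inside it by steps
$g\mapsto\si_s^{\pm1}g$. Our aim is to prove that $P$ is connected.

\subsection{Common lower bounds}

\begin{lemma}\label{Lem: lower}\
\begin{enumerate}
\item If $\si_s^{-1}g$ and $\si_t^{-1}g$ lie in $P$, then $\si_w^{-1}g\in P$
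for all $w\in W_{\{s,t\}}$. Here $m_{s,t}=\infty$ is allowed.
\item Let $T$ be spherical, and let $g,g'\in P$ satisfy $G_Tg=G_Tg'$. Then
there is $g_0\in P$ such that $g,g'\in G_T^+g_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $g\in P$, and \eqref{Eq: fiber} gives $\ep_i^*(b(g))=0$ for
$i\in I_s\cup I_t$. Apply Proposition \ref{Prop: descend} and Lemma
\ref{Lem: unfold}.

(ii) Choose $a,a'\in G_T^+$ with $z:=ag=a'g'$, and choose $D\in G_T^+$ having
$a$ and $a'$ as left divisors. Let $X$ be the set of left divisors $c$ of $D$
in $G_T^+$ such that $c^{-1}z\in P$. It is finite, contains $a$ and $a'$, and
is closed under taking left divisors. If $c\si_s$ and $c\si_t$ are distinct
elements of $X$, then $c\Delta_{s,t}\in X$ by (i). So the relation
$c\to c\si_s$ on $X$ is terminating and locally confluent. By Newman's lemma,
all maximal chains starting at $1$ end at the same element $c_0$. Then $a$ and
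$a'$ are left divisors of $c_0$, and we can take $g_0=c_0^{-1}z$.
\end{proof}

\subsection{Cells and facets}

A \emph{cell} is a pair $[T,g]:=(T,G_Tg)$ with $T$ spherical and $g\in P$.
Cells are ordered by inclusion in both entries. Thus $x'\le x$ means that
$x'=[T',g]$ and $x=[T,g]$ for some $g\in P$ and $T'\subset T$. Adapting
\cite{O1}, we define
$$
\nu[T,g]:=\pi_T|b(g)|\in V_+,\qquad h[T,g]:=\Ht(\nu[T,g]),
$$
and call $h$ the \emph{height}. These are well defined, since $\bR_i^{\pm1}$
changes the weight of each component by a multiple of $\al_i$.

Every height is a $\Z_{\ge0}$-linear combination of the finitely many positive
numbers $d_i\Ht(\pi_T\ga_{\vartheta(i)})$ with $\vartheta(i)\notin T$. Hence
only finitely many values of $h$ lie below a given bound. Moreover $h[T,g]=0$
if and only if $|b(g)|\in V_T$. For spherical $T'\subset T$, we have
$\pi_T\pi_{T'}=\pi_{T'}\pi_T=\pi_T$, so \eqref{Eq: pi} gives
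\begin{align}
\nu[T',g]-\nu[T,g]
&=\sum_{t\in T\setminus T'}(\vp_t^T,|b(g)|)\,\pi_{T'}\ga_t\label{Eq: down}\\
&=\sum_{t\in T\setminus T'}(\ga_t,\nu[T',g])\,\vp_t^T.\label{Eq: up}
\end{align}
All the vectors $\pi_{T'}\ga_t$ and $\vp_t^T$ in these sums lie in
$V_+\setminus\{0\}$.

Fix a cell $x$ with first entry $T$, and let $P_x:=\{g\in P\mid x=[T,g]\}$. The
\emph{facets} of $x$ are the cells $\ang{t,g}:=[T\setminus\{t\},g]$ with
$t\in T$ and $g\in P_x$. The \emph{value} of a facet is the well-defined number
$$
u\ang{t,g}:=(\vp_t^T,|b(g)|).
$$
By \eqref{Eq: down}, it has the same sign as $h\ang{t,g}-h(x)$. Two facets are
\emph{adjacent} if they can be written as $\ang{t,g}$ and $\ang{t',g}$ with the
same $g\in P_x$ and $t\ne t'$. Let $\Gamma^{<}$ and $\Gamma^{\le}$ be the
resulting graphs on the facets with $u<0$ and with $u\le0$ respectively.

We say that $x$ is \emph{unstable} if $h(x')<h(x)$ for some $x'\le x$. By
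\eqref{Eq: down}, this holds if and only if $\Gamma^<$ is non-empty.

\begin{prop}\label{Prop: facets}
If $x$ is unstable, then $\Gamma^<$ and $\Gamma^\le$ are connected.
\end{prop}

\begin{proof}
Let $\Gamma$ be either graph. Call a real number \emph{low} if it is $<0$ in
the case of $\Gamma^<$, and if it is $\le0$ in the case of $\Gamma^\le$. For
$g\in P_x$, put
$$
N(g):=\{\theta\in V_T\setminus\{0\}\mid M_{b(g)}(\theta)\text{ is low}\}.
$$
By convexity, a segment with ends in $N(g)$ lies in $N(g)$ provided that it
avoids $0$.

\smallskip\noindent
\emph{Step 1. We attach a component of $\Gamma$ to each point of $N(g)$.}
For $\rho=w^{-1}\vp_t$ with $w\in W_T$ and $t\in T$, set
$F_g(\rho):=\ang{t,\si_wg}$. This is well defined, because $\rho$ determines
$t$ and $W_{T\setminus\{t\}}w$, and $\si_{sw}=\si_s^{\pm1}\si_w$. By Lemma
\ref{Lem: convex} (i), the value of $F_g(\rho)$ is $M_{b(g)}(\rho)$.

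Let $\theta\in N(g)$. Write $\theta=\sum_t\lambda_tw^{-1}\vp_t$ with all
$\lambda_t\ge0$, and put
$\Sigma(\theta):=\{w^{-1}\vp_t\mid\lambda_t>0\}$. This set generates the
smallest cone of the Coxeter fan containing $\theta$, and depends only on
$\theta$. Since $M_{b(g)}$ is linear on this cone, at least one of the facets
$F_g(\rho)$, $\rho\in\Sigma(\theta)$, has a low value. Those that do are
pairwise adjacent, so they lie in one component $\kappa_g(\theta)$ of $\Gamma$.
We have $\Sigma(\theta)\subset\Sigma(\theta')$ for $\theta'$ near $\theta$.
Hence $\kappa_g$ is locally constant on $N(g)$.

\smallskip\noindent
\emph{Step 2. Let $s\in T$, and assume that $\Gamma=\Gamma^<$ or that $s$ is
not an isolated vertex of $T$. Then the image of $\kappa_{\si_sg}$ is contained
in the image of $\kappa_g$.}
Let $\theta\in N(\si_sg)$. Suppose first that $(\theta,\ga_s)\ge0$, and choose
$w$ with $w\theta\in C$ and $w\ga_s\in V_+$. From $\si_w\si_s=\si_{ws}$ we get
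$F_{\si_sg}(\rho)=F_g(s\rho)$ for $\rho\in\Sigma(\theta)$. By Lemma
\ref{Lem: convex} (ii), we have $s\theta\in N(g)$, and so
$\kappa_{\si_sg}(\theta)=\kappa_g(s\theta)$.

Otherwise $\theta=\theta_0-\lambda\ga_s$ with $\theta_0\perp\ga_s$ and
$\lambda>0$. By Lemma \ref{Lem: convex} (iii), the number
$M_{b(\si_sg)}(\theta_0)$ is low. If $\theta_0\ne0$, put $\theta_1=\theta_0$.
If $\theta_0=0$, then $0$ is low, so $\Gamma=\Gamma^\le$ and $s$ has a neighbor
$t$ in $T$. Lemma \ref{Lem: pole} then provides
$\theta_1\in\{\pm\vp_t\}\cap N(\si_sg)$. In both cases $\theta_1$ lies in
$N(\si_sg)$ and is orthogonal to $\ga_s$, while $\theta$ is not. So the segment
from $\theta$ to $\theta_1$ avoids $0$, and
$\kappa_{\si_sg}(\theta)=\kappa_{\si_sg}(\theta_1)=\kappa_g(\theta_1)$.

\smallskip\noindent
\emph{Step 3. We join a facet $F$ of negative value to any vertex $F'$ of
$\Gamma$.}
By Lemma \ref{Lem: lower} (ii), we can write $F=\ang{t,ag_0}$ and
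$F'=\ang{t',a'g_0}$ with $g_0\in P_x$ and $a,a'\in G_T^+$. Generators from
different connected components of $T$ commute. So we may assume that $a$
involves only the component of $t$, and $a'$ only the component of $t'$.

Suppose that $\Gamma=\Gamma^<$ or that $t'$ is not isolated in $T$. The facet
$F'$ lies in $\kappa_{a'g_0}(\vp_{t'})$. Applying Step 2 to the letters of $a'$
one by one, we join $F'$ in $\Gamma$ to some $F_{g_0}(\rho')$. In the same way,
Step 2 for the subgraph $\Gamma^<$ joins $F$ to some $F_{g_0}(\rho)$ with
$M_{b(g_0)}(\rho)<0$. On the segment from $\rho$ to $\rho'$, the convex
function $M_{b(g_0)}$ is negative except possibly at $\rho'$. Thus the segment
avoids $0$, and $\kappa_{g_0}(\rho)=\kappa_{g_0}(\rho')$. So $F$ and $F'$ are
joined in $\Gamma$.

Suppose now that $t'$ is isolated, so that $a'=\si_{t'}^n$. If $t\ne t'$, then
$F=\ang{t,aa'g_0}$ and $F'=\ang{t',aa'g_0}$ are adjacent. If $t=t'$, then
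$a=\si_t^m$ and $\vp_t=\ga_t/2$. Since $u(F)+u(F')<0$, Lemma
\ref{Lem: rank one} (ii) forces $m=n$, that is, $F=F'$.
\end{proof}

\begin{corollary}\label{Cor: ties}
Let $x'\le x$ and $\nu(x')=\nu(x)$. If $x$ is unstable, then so is $x'$.
\end{corollary}

\begin{proof}
Write $x'=[T',g]$ and $x=[T,g]$. We use induction on $|T|$, and may assume
$T'\ne T$. The vectors $\pi_{T'}\ga_t$ in \eqref{Eq: down} are linearly
independent. So $x'$ lies below a facet $F$ of value $0$, and $\nu(F)=\nu(x)$.
By induction, it is enough to prove that every facet of value $0$ is unstable.

Let $F=\ang{t,g_1}$ have value $0$, and let $F'=\ang{t',g_1}$ be adjacent to
it. Put $y=[T\setminus\{t,t'\},g_1]$, which lies below both. If $u(F')<0$, then
$h(y)<h(x)=h(F)$ by \eqref{Eq: down}, so $F$ is unstable. Suppose that
$u(F')=0$ and $F'$ is unstable. Then $\nu(y)=\nu(F')=\nu(F)$. So $y$ is
unstable by induction, and hence so is $F$. By Proposition \ref{Prop: facets},
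every facet of value $0$ is joined in $\Gamma^\le$ to one of negative value.
These two implications therefore finish the proof.
\end{proof}

\subsection{Lowering paths}

A \emph{path of cells} is a finite sequence of cells in which consecutive terms
are comparable. For a cell $x$, let $L(x)$ be the set of cells that are
comparable with $x$ and have height $<h(x)$.

\begin{lemma}\label{Lem: link}\
\begin{enumerate}
\item Any two elements of $L(x)$ are joined by a path in $L(x)$.
\item If $x'\le x$ and $h(x')=h(x)$, then $L(x)$ and $L(x')$ are both empty or
have a common element.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=[T,g]$ and $J=\{s\in S\mid(\ga_s,\nu(x))>0\}$. Then $J\cap T=\emptyset$,
and $T\cup J$ is spherical by Lemma \ref{Lem: PF}.

(i) By \eqref{Eq: up}, the cell $[T\cup J',g]$ lies in $L(x)$ for every
non-empty $J'\subset J$. The same formula shows that, if $[T'',g]\in L(x)$ and
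$T''\supset T$, then $T''$ contains some $s\in J$. We obtain the path
$$
[T'',g]\ge[T\cup\{s\},g]\le[T\cup J,g]
$$
in $L(x)$. So the elements of $L(x)$ above $x$ are joined to each other.

By \eqref{Eq: down}, an element of $L(x)$ below $x$ lies below a facet of
negative value, and such facets belong to $L(x)$. Two adjacent facets
$\ang{t,g_1}$ and $\ang{t',g_1}$ of negative value lie above
$[T\setminus\{t,t'\},g_1]\in L(x)$. Since $\Gamma^<$ is connected, the elements
of $L(x)$ below $x$ are joined to each other. Finally, a cell below $x$ is
comparable with a cell above $x$.

(ii) We may choose $g$ so that $x'=[T',g]$. If $\nu(x')\ne\nu(x)$, then
$h(x')=h(x)$ and \eqref{Eq: down} give $u\ang{t,g}<0$ for some
$t\in T\setminus T'$. This facet belongs to both sets. Let $\nu(x')=\nu(x)$. If
$J\ne\emptyset$, then $[T\cup J,g]$ belongs to both sets. If $J=\emptyset$,
then \eqref{Eq: up} shows that $L(x)$ and $L(x')$ consist of cells below $x$
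and $x'$ respectively. Thus $L(x')\subset L(x)$. If $L(x)$ is non-empty, then
so is $L(x')$ by Corollary \ref{Cor: ties}.
\end{proof}

\begin{theorem}\label{Thm: connected}
For any $\cb\in\hB$ and $m\in\Z$, the set
$P_m=\{g\in G\mid g\cdot\cb\in\hB_{\ge m}\}$ is connected (possibly empty).
\end{theorem}

\begin{proof}
A finite path in $G$ is contained in $P_l$ for all sufficiently small $l$. So
it is enough to show that two elements of $P_{l+1}$ which are joined in $P_l$
are also joined in $P_{l+1}$. After shifting $\cb$, we may take $l=0$.

Let $g,g'\in P_1$ be joined in $P$. Replace each step between $g_1$ and
$\si_sg_1$ by $[\emptyset,g_1]\le[\{s\},g_1]\ge[\emptyset,\si_sg_1]$. This
gives a path of cells $x_0,\dots,x_r$ from $[\emptyset,g]$ to $[\emptyset,g']$.
Its ends have height $0$.

Suppose that its greatest height $\eta$ is positive. Let $x_j,\dots,x_k$ be a
maximal run of consecutive terms of height $\eta$. Then $x_{j-1}\in L(x_j)$ and
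$x_{k+1}\in L(x_k)$. By Lemma \ref{Lem: link} (ii), all the sets
$L(x_j),\dots,L(x_k)$ are non-empty, and consecutive ones meet. By Lemma
\ref{Lem: link} (i), we can join $x_{j-1}$ to $x_{k+1}$ through cells of height
$<\eta$. Doing so for each run lowers the greatest height. Only finitely many
values of $h$ lie below $\eta$, so we eventually get a path all of whose cells
have height $0$.

For a cell $x=[T,g_1]$ of height $0$, put $Q(x):=G_Tg_1\cap P_1$. Let $w$ be
the longest element of $W_T$ and $b=b(\si_wg_1)$. We have $\ep_i^*(b)=0$ for
$\vartheta(i)\in T$ by \eqref{Eq: fiber}, and for $\vartheta(i)\notin T$
because $|b|\in V_T$. Hence $b=\hv$ and $\si_wg_1\in Q(x)$, so $Q(x)$ is
non-empty. It is connected, since $G_T^+Q(x)=Q(x)$ and any $g_2,g_3\in Q(x)$
satisfy $ag_2=a'g_3$ for some $a,a'\in G_T^+$. Finally, $x'\le x$ implies
$Q(x')\subset Q(x)$. So the union of the sets $Q(x)$ along our path is a
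connected subset of $P_1$ containing $g$ and $g'$.
\end{proof}

\section{Faithful action on \texorpdfstring{$\hB$}{the extended crystal}}
\label{Sec: main}

We can now prove the main result. The case of the trivial folding, where
$G=\bg_\cmA$, is the statement in the introduction.

\begin{theorem}\label{Thm: main}
Let $\cmA$ be a symmetrizable generalized Cartan matrix, and let $G$ be the
Artin group of a folding of $\cmA$. Let $\cb\in\hB_{\ge0}$ satisfy
$\ep_i^*(b_0)>0$ for all $i\in I$.
\begin{enumerate}
\item For $g\in G$, we have $g\cdot\cb\in\hB_{\ge0}$ if and only if
$g\in G^+$.
\item The stabilizer of $\cb$ in $G$ is trivial.
\end{enumerate}
Such an element $\cb$ always exists. In particular, $G$ acts faithfully on
$\hB$.
\end{theorem}

\begin{proof}
The existence of $\cb$ is checked in Example \ref{Ex: base} below.

(i) We have $G^+\subset P$, and $P$ is connected by Theorem
\ref{Thm: connected}. So it suffices to prove that
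\begin{equation}\label{Eq: closed}
a\in G^+\ \text{ and }\ \si_s^{-1}a\in P
\quad\Longrightarrow\quad\si_s^{-1}a\in G^+ .
\end{equation}
Let $\ell\colon G\to\Z$ be the homomorphism sending each generator to $1$. We
use induction on $\ell(a)$. The case $a=1$ does not occur, since
$\si_s^{-1}\in P$ would give $\ep_i^*(b_0)=0$ for $i\in I_s$ by
\eqref{Eq: fiber}.

Write $a=\si_ta_1$ with $a_1\in G^+$. We may assume $t\ne s$. For each integer
$k$ with $1\le k\le m_{s,t}$, put
$$
a_k:=(\underbrace{\si_t\si_s\si_t\cdots}_{k\text{ factors}})^{-1}a .
$$
All the $a_k$ lie in $P$ by Lemma \ref{Lem: lower} (i). Each $a_{k+1}$ is
$\si_s^{-1}a_k$ or $\si_t^{-1}a_k$, and $\ell(a_k)=\ell(a)-k<\ell(a)$. So the
induction hypothesis shows successively that all the $a_k$ lie in $G^+$. This
forces $m:=m_{s,t}\le\ell(a)$. Hence $m$ is finite and
$a=\Delta_{s,t}a_m\in\si_sG^+$, which proves \eqref{Eq: closed}.

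(ii) If $g$ fixes $\cb$, then $g$ and $g^{-1}$ lie in $G^+$ by (i). So $g$ is a
positive element with $\ell(g)=0$, that is, $g=1$.
\end{proof}

\begin{example}\label{Ex: base}
Let $I=\{1,\dots,r\}$. Define positive integers $n_k$ and elements
$b^{(k)}\in\B$ by
$$
n_k:=1-\sum_{j<k}a_{k,j}n_j,\qquad
b^{(k)}:=\tf_k^{n_k}\cdots\tf_2^{n_2}\tf_1^{n_1}\hv .
$$
The weight of $b^{(k-1)}$ does not involve $\al_k$. So
$\ep_k(b^{(k-1)})=\ep_k^*(b^{(k-1)})=0$ and $\varphi_k(b^{(k-1)})=n_k-1$. By
\eqref{Eq: star zero} we get $\ep_k^*(b^{(k)})=1$, and the operators $\tf_j$
with $j>k$ do not change this value. Thus Theorem \ref{Thm: main} applies to
the sequence $\cb^\circ$ with $b^{(r)}$ in position $0$ and $\hv$ elsewhere. In
affine type $A_2^{(1)}$, for instance, $b^{(3)}=\tf_3^4\tf_2^2\tf_1\hv$.
\end{example}

\begin{remark}
For $G=\bg_\cmA$, the hypothesis on $b_0$ is also necessary for (i). Indeed, if
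$\ep_i^*(b_0)=0$, then $r_i^{-1}\cdot\cb\in\hB_{\ge0}$ by \eqref{Eq: R}.
\end{remark}

The bosonic extension $\widehat{\mathcal A}$ of $\cmA$ has a global basis
indexed by $\hB$. By \cite[Section 3]{KKOP24}, the group $\bg_\cmA$ acts on
$\widehat{\mathcal A}$ by algebra automorphisms, and $r_i$ permutes this basis
according to $\bR_i$. We therefore obtain the following extension of the main
theorem of \cite{KKOP25}.

\begin{corollary}\label{Cor: bosonic}
For every symmetrizable $\cmA$, the action of $\bg_\cmA$ on
$\widehat{\mathcal A}$ is faithful.
\end{corollary}

\begin{remark}
Since $G$ acts through $\iota$, Theorem \ref{Thm: main} also shows that
$\iota\colon G\to\bg_\cmA$ is injective and that
$\iota^{-1}(\bg_\cmA^+)=G^+$, for every folding. For the unfoldings used in
\cite{O2}, injectivity can also be read off from the stabilizer theorem of that
paper.
\end{remark}

\section{The word problem}\label{Sec: word}

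We compute the action in the coordinates that come from iterating
\eqref{Eq: Psi} (\cite{K93}, see also \cite{NZ}). The matrix $\cmA$ is fixed,
and implied constants depend on it. An \emph{operation} means an addition, a
subtraction or a comparison of integers.

For $i_1,\dots,i_L\in I$, apply $\Psi_{i_L}$, then apply $\Psi_{i_{L-1}}$ to
the first factor, and so on. This gives a strict embedding of $\B$ into
$\B\otimes B_{i_1}\otimes\cdots\otimes B_{i_L}$. We call
$((i_1,a_1),\dots,(i_L,a_L))$ a \emph{code of length $L$} for $b$ if the image
of $b$ is
$$
\hv\otimes b_{i_1}(-a_1)\otimes\cdots\otimes b_{i_L}(-a_L).
$$
In this case $b=\tf_{i_L}^{*a_L}\cdots\tf_{i_1}^{*a_1}\hv$ with all $a_k\ge0$.
So $\|b\|:=\sum_ka_k$ is the sum of the coefficients of $-\wt b$, and it
vanishes only for $b=\hv$. The empty list is a code for $\hv$. Since
$\Psi_i(\hv)=\hv\otimes b_i(0)$, we may put $(i,0)$ in front of any code.

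\begin{lemma}\label{Lem: code}
Suppose that a code of length $L$ for $b$ is given, together with $i\in I$ and
$c\in\Z_{\ge0}$.
\begin{enumerate}
\item In $O(L+1)$ operations one can compute $\ep_i(b)$, $\varphi_i(b)$, a code
of length $L$ for $\te_i^{\max}b$, and a code of length $L+1$ for $\tf_i^cb$.
\item In $O(L^2+1)$ operations one can compute a code of length $L$ for $b^*$.
\end{enumerate}
The integers that occur are $O(\|b\|+c+1)$ in {\rm(i)} and $O(\|b\|+1)$ in
{\rm(ii)}.
\end{lemma}

\begin{proof}
(i) Put $x_0=\hv$ and $x_k=x_{k-1}\otimes b_{i_k}(-a_k)$. One pass from left to
right gives all $\wt x_k$ and $\varphi_i(x_k)$ by \eqref{Eq: tensor}, and hence
$\varphi_i(b)$ and $\ep_i(b)$. In a second pass from right to left,
\eqref{Eq: tensor} divides a given power of $\te_i$ or $\tf_i$ between
$x_{k-1}$ and the $k$-th factor. Each step of either pass takes a bounded
number of operations.

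It remains to see that the first factor $\hv$ is unchanged. For $\te_i^{\max}$
this holds because $\te_i\hv=0$ while $\te_i^{\max}b\ne0$. For $\tf_i^c$, we
first put $(i,0)$ in front of the code, and use
$\tf_i^{c'}(\hv\otimes b_i(0))=\hv\otimes b_i(-c')$ for $c'\ge0$.

(ii) We have $b^*=\tf_{i_L}^{a_L}\cdots\tf_{i_1}^{a_1}\hv$. Start from the
empty code and apply (i) $L$ times.

The bounds on the integers are immediate from \eqref{Eq: tensor}.
\end{proof}

\begin{theorem}\label{Thm: word}
Let $G$ be an Artin group of finite rank. There is an algorithm that takes a
word of length $n$ in the generators $\si_s^{\pm1}$ and decides, in $O(n^5)$
bit operations, whether the element $g$ that it represents lies in $G^+$, and
whether $g=1$. The implied constant depends on $G$.
\end{theorem}

\begin{proof}
Take the folding of Example \ref{Ex: folding} (ii) and the element $\cb^\circ$
of Example \ref{Ex: base}. Its $0$-th component has a code of length $|I|$ by
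Lemma \ref{Lem: code}. We compute codes for the components of
$g\cdot\cb^\circ$ by applying at most $|I|n$ operators $\bR_i^{\pm1}$ in turn.

Consider one such operator. By \eqref{Eq: R}, each new component is obtained
from two old ones by a bounded number of the procedures in Lemma
\ref{Lem: code}, the starred operators being conjugates by $*$. Exactly two of
these procedures apply a power of $\tf_i$, so the length of the code grows by
$2$. The interval of positions outside which all components equal $\hv$ grows
by at most $1$. The exponents of the two powers are bounded by a constant times
$\max_k\|b_k\|$. So this maximum is multiplied by at most a constant, and the
same bound holds for the intermediate elements.

At every stage we thus store $O(n)$ codes of length $O(n)$, and all integers
have $O(n)$ bits. One operator costs $O(n)\cdot O(n^2)$ operations on such
integers, that is, $O(n^4)$ bit operations. The total cost is $O(n^5)$.

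By Theorem \ref{Thm: main}, we have $g\in G^+$ if and only if all the integers
$a_k$ in the codes at negative positions are zero. Finally, $g=1$ if and only
if $g\in G^+$ and the exponent sum of the word is $0$.
\end{proof}

\end{document}
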